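\documentclass[twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\nn}[1]{[\![#1]\!]}

\begin{document}

\title[The Weyl constant of the $p$-Laplace operator]{On the dependence
on $p$ of the Weyl constant of the $p$-Laplace operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

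\begin{abstract}
We determine, to first order at $p=2$, the asymptotics of the high
variational eigenvalues of the Dirichlet $p$-Laplace operator, for any
bounded open set and any of the usual indices. The coefficient is explicit
and is the one produced by a Gaussian random wave. As a consequence, for
$p<2$ close to $2$ the nonvariational eigenvalues of almost every rectangle
have positive upper density.
\end{abstract}
\maketitle

%--------------------------------------------------------------------
\section{Introduction}
Let $\Omega$ be a nonempty bounded open subset of $\R^N$, with $N\geq2$,
and let $1<p<\infty$. The variational eigenvalues of the problem
\begin{equation}\label{eq:main}
\begin{cases}
-\Delta_pu=\lambda|u|^{p-2}u&\qquad\text{in $\Omega$}\,,\\
u=0&\qquad\text{on $\partial\Omega$}
\end{cases}
\end{equation}
are the numbers
\[
\lambda_p^{(m)}=\inf_{i(K)\geq m}\ \max_{u\in K}\,Q_p(u)^p\,,
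\qquad Q_p(u)=\frac{\|\nabla u\|_p}{\|u\|_p}\,,
\]
where $K$ runs over the compact symmetric subsets of
$W^{1,p}_0(\Omega)\setminus\{0\}$ and $i$ is a topological index. We will
only use that $i(K)\leq k$ if there is an odd continuous map
$K\to S^{k-1}$, and that $i(K)\geq k$ if there is an odd continuous map
$S^{k-1}\to K$. This covers the genus, the cohomological index, the cogenus
and all the indices considered in~\cite{dm}.

For fixed $m$, the dependence on $p$ is rather well understood. After the
work of Lindqvist~\cite{l93} on $\lambda_p^{(1)}$, the continuity has been
characterized by Degiovanni and Marzocchi~\cite{dm}. First order expansions
at $p=2$ can be found in~\cite{b1,fps}. They depend on the eigenfunctions
of the Laplace operator in $\Omega$ and are not uniform in~$m$.

Much less is known as $m\to\infty$. The order of growth $m^{p/N}$ was found
in~\cite{f,gp}, and Friedlander~\cite{f} conjectured a Weyl law
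\begin{equation}\label{eq:weyl}
\bigl(\lambda_p^{(m)}\bigr)^{1/p}\sim c_N(p)\,\bigl(m/|\Omega|\bigr)^{1/N}\,.
\end{equation}
For Lipschitz domains this has been proved by Mazurowski~\cite{m} for the
cohomological index and by Bobkov~\cite{b2} for the cogenus. The proofs rely
on superadditivity and do not identify the constant. One has
$c_N(2)=2\pi|B_1|^{-1/N}$, where $B_1$ is the unit ball. The question of its
value for $p\neq2$ goes back to~\cite{f} and is singled out as a deep
problem in~\cite{b2}, where upper bounds are given.

Our purpose is to answer this question to first order at $p=2$. In
Theorem~\ref{thm:main} we prove, for every $\Omega$ and every index, an
estimate which in the setting of~\eqref{eq:weyl} reads
\begin{equation}\label{eq:exp}
c_N(p)=c_N(2)\,\bigl(1-\beta_N\,(p-2)+o(p-2)\bigr)\,,
\end{equation}
where
\[
\beta_N=\frac14\left[\log N+\frac{\Gamma'}{\Gamma}\Bigl(\frac32\Bigr)
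-\frac{\Gamma'}{\Gamma}\Bigl(\frac N2+1\Bigr)\right]>0\,.
\]
For instance, $\beta_2=(1-\log2)/4$ and $\beta_3=(\log3-2/3)/4$. The number
$-\beta_N$ is the derivative at $p=2$ of $\log Q_p(u)$ when $u$ is the
isotropic Gaussian wave proposed by Berry~\cite{berry} as a model for the
eigenfunctions of chaotic billiards. Here no assumption of chaos is made.
The Gaussian law is forced by the topology of the minimax, also on a cube.

We then apply~\eqref{eq:exp} to the question whether all the eigenvalues
of~\eqref{eq:main} are variational. A negative answer has been given
in~\cite{b1} for some rectangles and $p>2$ close to $2$, and further examples
have been found in~\cite{fp,fps}. For given $p$ and $\Omega$, these results
provide finitely many nonvariational eigenvalues. In Theorem~\ref{thm:rect}
we show that, for $p<2$ close to $2$ and almost every rectangle, they have
positive upper density.

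The proof of~\eqref{eq:exp} has two main ingredients. The first one is that a
set of large genus carries a sub-Gaussian probability measure
(Theorem~\ref{thm:measure}). This is a nonlinear form of the low $M^*$
estimate of~\cite{pt,gordon}. The second one is that a sub-Gaussian random
wave is locally a mixture of Gaussian waves (Theorem~\ref{thm:wave}). Here
we use a splitting into sectors as in Bourgain~\cite{bourgain}, a choice of
scale as in the entropy decrement argument of Tao~\cite{tao}, and an estimate
in the spirit of velocity averaging~\cite{glps}. The principle that entropy
can force a wave to be Gaussian appears, for regular trees,
in~\cite{bs}.

Let us stress that we do not find $c_N(p)$ for any single $p\neq2$, that
we obtain no rate for the remainder in~\eqref{eq:exp}, and that nothing is
claimed about the shape of individual eigenfunctions.

%--------------------------------------------------------------------
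\section{A measure on the sets of large genus}
We denote by $\gamma$ the genus, with $\gamma(\emptyset)=0$. Recall that, if
$X$ is compact and symmetric with $0\notin X$, and $\Psi:X\to\R^j$ is odd and
continuous, then
\begin{equation}\label{eq:genus}
\gamma(X)\leq\gamma(\Psi^{-1}(0))+j\,.
\end{equation}
We also need Gordon's comparison theorem~\cite{gordon}, in the form given
in~\cite{toh}. Let $S_1\subseteq\R^n$ and $S_2\subseteq\R^k$ be compact, let
$\psi$ be continuous on $S_1\times S_2$, and let $G\in\R^{k\times n}$,
$g\in\R^n$, $g'\in\R^k$ have independent standard Gaussian entries. Then, for
every $c\in\R$,
\begin{multline}\label{eq:gordon}
\mathbb P\Bigl(\min_{b\in S_1}\max_{y\in S_2}\,[y\cdot Gb+\psi(b,y)]<c\Bigr)\\
\leq2\,\mathbb P\Bigl(\min_{b\in S_1}\max_{y\in S_2}\,
[\,|b|\,g'\cdot y+|y|\,g\cdot b+\psi(b,y)]\leq c\Bigr)\,.
\end{multline}

\begin{thm}\label{thm:measure}
Let $Y$ be a compact symmetric subset of the closed unit ball of $\R^n$, with
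$0\notin Y$ and $\gamma(Y)>k$ for some integer $k\geq30$. Then there exists a
probability measure $\nu$ on $Y$ such that
\[
\int_Ye^{b\cdot v}\,d\nu(v)\leq e^{32|b|^2/k}\qquad\forall b\in\R^n\,.
\]
\end{thm}
\begin{proof}
Let $f$ be a convex combination of functions $v\mapsto\cosh(b\cdot v)-1$ and
let $a=2/\sqrt k$. We claim that
\begin{equation}\label{eq:claim}
\min_Yf\leq\E f(4ag)\,.
\end{equation}
It is enough to prove this after adding $\eps|v|^2$ to $f$. Then $f$ is even,
strictly convex and coercive, $f(0)=0$, and the conjugate $f^*$ is finite.

We apply~\eqref{eq:gordon} with $S_1$ a ball centered at $0$, $S_2$ the
sphere of radius $a$, $\psi=f^*(b)-|b|$ and $c=-4\E f(ag)$. If $a|g'|\geq1$,
the minimax on the right is at least $-f(ag)$. By the inequalities of
Chebyshev and Markov,
\[
\mathbb P(a|g'|<1)\leq\frac{32}{9k}\leq\frac18\,,\qquad
\mathbb P(f(ag)\geq-c)\leq\frac14\,.
\]
Hence the left hand side of~\eqref{eq:gordon} is at most $3/4$. Letting the
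radius of $S_1$ go to infinity, we find a matrix $G$ such that
$a|Gb|+f^*(b)-|b|\geq c$ for all $b$. Let $F=(\ker G)^\perp$, so that
$\dim F\leq k$. For $|v|\leq1$, convex duality gives
\[
\min_{e\in F}f(v-e)=\sup_{b\in\ker G}\,(b\cdot v-f^*(b))
\leq4\E f(ag)\leq\E f(4ag)\,.
\]
The minimizer $e(v)$ is odd and continuous in $v$. Since $\gamma(Y)>k$, it
vanishes at some $v\in Y$, and~\eqref{eq:claim} follows.

Thus the convex set of the functions $f-\E f(4ag)$ does not meet the open
cone of positive functions in $C(Y)$. By the Hahn--Banach theorem there is a
probability measure $\nu$ on $Y$ with
$\int\cosh(b\cdot v)\,d\nu\leq e^{8a^2|b|^2}$ for all $b$. Its symmetrization
has the required property.
\end{proof}

%--------------------------------------------------------------------
\section{Behavior of sub-Gaussian waves}
Let $\T=\R^N/2\pi\Z^N$, endowed with the normalized Lebesgue measure. We
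denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and
the norm of $L^2(\T)$, and by $F_M$ the Fej\'er kernel of degree $M$ in each
variable. We set $D=\sqrt{-\Delta}$ and $\cR=\nabla D^{-1}$, with $\cR1=0$,
and
\[
T_Mv=F_M*(\cR v\otimes\cR v)\,.
\]
This is a field of positive semidefinite matrices. If $G$ is a function on
$\R\times\R^N$ and $\Sigma$ is a positive semidefinite matrix, we set
\[
\widehat G(\Sigma)=\E\,G\bigl((\tr\Sigma)^{1/2}g_0,\ \Sigma^{1/2}g\bigr)\,,
\]
where $(g_0,g)$ is a standard Gaussian vector in $\R\times\R^N$.

\begin{thm}\label{thm:wave}
Let $A,K,\eta>0$ and let $G$ be continuous with polynomial growth. Then there
exist $M$ and $R_0$ with the following property. If $R\geq R_0$ and $v$ is a
random real trigonometric polynomial with frequencies in
\[
\Xi=\{\xi\in\Z^N:\ \bigl||\xi|-R\bigr|\leq A\}
\]
such that
\begin{equation}\label{eq:sub}
\E\,e^{\langle v,b\rangle}\leq\exp\bigl(KR^{1-N}\|b\|^2\bigr)
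\qquad\forall b\in L^2(\T;\R)\,,
\end{equation}
then
\begin{equation}\label{eq:wave}
\left|\E\int_\T G(v,\nabla v/R)\,dx-\E\int_\T\widehat G(T_Mv)\,dx\right|
\leq\eta\,.
\end{equation}
\end{thm}

It is enough to show that the left hand side of~\eqref{eq:wave} tends to $0$
along any sequence with $R\to\infty$, $M\to\infty$ and $M/R\to0$. We fix such
a sequence; all the estimates below are meant for $R$ large.

Write $v=\sum_\Xi a_\xi e^{i\xi\cdot x}$ and
$\nn{f}_q=(\E\int_\T|f|^q)^{1/q}$. From~\eqref{eq:sub} we get, for any complex
numbers $c_\xi$ and any $q<\infty$,
\begin{gather}
\label{eq:subc}
\E\exp\Bigl(\re\sum a_\xi c_\xi\Bigr)\leq
\exp\Bigl(KR^{1-N}\sum|c_\xi|^2\Bigr)\,,\\
\label{eq:mom}
\nn{\textstyle\sum a_\xi c_\xi e^{i\xi\cdot x}}_q^2\leq
C_qR^{1-N}\sum|c_\xi|^2\,.
\end{gather}
If $U\subseteq S^{N-1}$ is Jordan measurable, a comparison of volumes shows
that at most $C(|U|+o(1))R^{N-1}$ points of $\Xi$ have direction in $U$. In
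particular $v$, $\nabla v/R$ and $T_Mv$ are bounded in all the norms
$\nn{\cdot}_q$.

Fix a small $\delta>0$. Intersect the Voronoi cells of a maximal
$\delta$-separated subset of $S^{N-1}$ with the hemisphere $\{\omega_N>0\}$
and shrink them slightly. We obtain disjoint, compact, Jordan measurable sets
$U_1,\dots,U_J$ which cover the hemisphere up to measure $\delta$, with
$J\leq C\delta^{1-N}$. Choose $\omega_j\in U_j$ and set
\[
v_j=\sum_{\xi/|\xi|\in U_j}a_\xi e^{i\xi\cdot x}\,,\qquad
Y_j=2\re\bigl(v_j\,(1,i\omega_j)\bigr)\,,\qquad
T=2\sum_j|v_j|^2\,\omega_j\otimes\omega_j\,.
\]
By~\eqref{eq:mom} we have, with constants independent of $\delta$,
\begin{equation}\label{eq:sect}
\begin{gathered}
\nn{v_j}_q\leq C_q\delta^{(N-1)/2}\,,\\
\nn{(v,\nabla v/R)-\textstyle\sum Y_j}_2+
\nn{(v,\cR v)-\textstyle\sum Y_j}_2\leq C\sqrt\delta\,.
\end{gathered}
\end{equation}

The main point is that the value of one sector cannot be predicted from the
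values of the others.

\begin{lem}\label{lem:ent}
Let $\delta$ and $j$ be fixed and let $f:\mathbb C^{J-1}\to\mathbb C$ be
Lipschitz continuous with $|f|\leq1$. Then
\[
\lim_{R\to\infty}\E\int_\T v_j\,f\bigl((v_k)_{k\neq j}\bigr)\,dx=0\,.
\]
\end{lem}
\begin{proof}
Let $0<\eps<1$. In this proof the constants may depend on $\delta$ and $f$,
but not on $\eps$ or $R$. Let $n$ be an integer with $n/(2\pi R)\to1$, to be
specified below. Let $x$ be uniformly distributed in $\T$ and independent of
$v$. For $y\in(\Z/n\Z)^{N-1}$ and $s\geq0$, set
\[
w_k^s(y)=v_k\Bigl(x+\frac{2\pi}n(y,s)\Bigr)\,.
\]
These random fields are jointly stationary in $y$.

\emph{Step 1: propagation.}
Take smooth functions $0\leq\chi_k\leq1$ with disjoint compact supports in the
open unit ball of $\R^{N-1}$, such that $\chi_k=1$ near the projection of
$U_k$. For $y\in\Z^{N-1}$ let
\[
\kappa_k^s(y)=(2\pi)^{1-N}\int\chi_k(\theta)\,
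e^{i(y\cdot\theta+s\sqrt{1-|\theta|^2})}\,d\theta\,.
\]
For the frequencies $\xi$ of $v_k$, the distance of $2\pi\xi/n$ from $U_k$
tends to $0$ uniformly. Hence, for fixed $s$, we have
$\E|w_k^s-\kappa_k^s*w_k^0|^2\to0$.

The map $\theta\mapsto\theta/\sqrt{1-|\theta|^2}$ is injective. Therefore the
images of the supports of the $\chi_k$ have bounded open neighborhoods $O_k$
at mutual distance at least $c>0$ in the maximum norm. For $y\notin sO_k$,
integration by parts gives $|\kappa_k^s(y)|\leq C(s+|y|)^{-N}$. So the
restriction $\tilde\kappa_k^s$ of $\kappa_k^s$ to $sO_k$ differs from
$\kappa_k^s$ by at most $C/s$ in $\ell^1$. In particular, for $s\geq1$ the
convolution with $\tilde\kappa_k^s$ has norm at most $C$ in $\ell^2$.

Let $\bar w_k(y)$ be $w_k^0(y)$ rounded to the lattice $\eps(\Z+i\Z)$, and let
$\tilde w_k=\tilde\kappa_k^s*\bar w_k$. By stationarity, for each fixed
$s\geq1/\eps$ and $R$ large we have
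\begin{equation}\label{eq:approx}
\E|\tilde w_k(y)-w_k^s(y)|^2\leq C\eps^2\,.
\end{equation}

\emph{Step 2: choice of the scale.}
Fix an integer $L\geq3/c$. Consider the grid of cubes of side $r$ and take
$s=Lr$. If $Q$ is a cube of the grid, $\tilde w_j|_Q$ depends only on the
values of $\bar w=(\bar w_k)_k$ in $Q-sO_j$, while
$(\tilde w_k|_Q)_{k\neq j}$ depends only on those in
$Q-s\bigcup_{k\neq j}O_k$. No cube of the grid meets both these sets. Both
are contained in a cube of side $L'r$ made of cubes of the grid, where the
integer $L'\geq2$ does not depend on $r$.

Let $r^{N-1}H(r)$ be the Shannon entropy of the restriction of $\bar w$ to a
cube of side $r$. Since $\bar w(0)$ has bounded second moment, we have
$0\leq H(r)\leq H_0$, where $H_0$ depends on $\eps$ but not on $r$ or $R$. By
the subadditivity of the entropy, the mutual information satisfies
\[
I\bigl(\tilde w_j|_Q\,;\,(\tilde w_k|_Q)_{k\neq j}\bigr)\leq
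(L'r)^{N-1}\bigl(H(r)-H(L'r)\bigr)\,.
\]
Fix integers $r_0\geq1/\eps$ and $l_0\geq H_0(L')^{N-1}\eps^{-2}$, and take
$n$ divisible by $r_0(L')^{l_0}$. By telescoping, one of the finitely many
scales $r=r_0(L')^l$, $0\leq l<l_0$, satisfies
\begin{equation}\label{eq:info}
I\bigl(\tilde w_j|_Q\,;\,(\tilde w_k|_Q)_{k\neq j}\bigr)\leq\eps^2r^{N-1}\,.
\end{equation}

\emph{Step 3: conclusion.}
Let $b(y)=f((\tilde w_k(y))_{k\neq j})$. Let $b'$ be a random field independent
of $(v,x)$, whose restrictions to the cubes $Q$ are independent and
distributed as $b|_Q$. Denote by $\E'$ the expectation in $b'$. The
variational formula for the relative entropy and~\eqref{eq:info} give
\[
\eps\,\E\re\sum_Q\tilde w_jb\leq\eps^2r^{N-1}+
\E\log\E'\exp\Bigl(\eps\re\sum_Q\tilde w_jb'\Bigr)\,.
\]
We add over the cubes, replace $\tilde w_j$ with $w_j^s$ on the right by means
of~\eqref{eq:approx}, and use Jensen's inequality. We obtain
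\[
\eps\,n^{N-1}\,\E\re\bigl(\tilde w_j(0)b(0)\bigr)\leq C\eps^2n^{N-1}+
\log\E'\,\E\exp\Bigl(\eps\re\sum_yw_j^s(y)b'(y)\Bigr)\,.
\]
For fixed $x$ and $b'$, the last sum has the form $\sum a_\xi c_\xi$. Here
$\xi=(\xi',\xi_N)$ runs over the frequencies of $v_j$ and
$|c_\xi|=|\sum_yb'(y)e^{2\pi i\xi'\cdot y/n}|$. Since $|\xi'|<n/2$ and $U_j$
is away from the equator, each class of $\xi'$ modulo $n$ contains at most
$C$ of these frequencies. By Parseval's identity,
$\sum|c_\xi|^2\leq Cn^{2(N-1)}$. Then~\eqref{eq:subc} shows that the logarithm
is at most $C\eps^2n^{N-1}$.

Therefore $\E\re(\tilde w_j(0)b(0))\leq C\eps$. By~\eqref{eq:approx} it
follows that $\re\E\int_\T v_jf\leq C\eps$. Since $f$ may be multiplied by any
constant of modulus one, the assertion follows.
\end{proof}

\begin{lem}\label{lem:aver}
With $C$ independent of $\delta$, the following facts hold:
\begin{itemize}
\item[$(a)$] $\nn{\sum_jc_jv_j^2}_2\leq C\sqrt\delta\,\max|c_j|$ for any
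complex numbers $c_j$;
\item[$(b)$] $\nn{T-T_Mv}_1\leq C\sqrt\delta$.
\end{itemize}
\end{lem}
\begin{proof}
By~\eqref{eq:sect} we have $\sum_j\nn{v_j}_4^4\leq C\delta^{N-1}$. The
frequencies of $v_j^2$ lie within $C\delta R$ of $2R\omega_j$. These balls
have bounded overlap, whence~$(a)$.

The products $v_jv_k$, and $v_j\overline{v_k}$ with $j\neq k$, have frequencies
of modulus at least $c(\delta)R$, so they are annihilated by $F_M$.
By~\eqref{eq:sect} we infer that $\nn{T_Mv-F_M*T}_1\leq C\sqrt\delta$. The
frequencies $|\zeta|\leq A/\delta$ contribute $o(1)$ to $\nn{T-F_M*T}_2$,
because $M\to\infty$. Now let $\zeta=\xi-\tilde\xi$ be a frequency of
$|v_j|^2$ with $|\zeta|>A/\delta$. From $|\zeta\cdot(\xi+\tilde\xi)|\leq4AR$
we get $|\zeta\cdot\omega_j|\leq C\delta|\zeta|$. For given $\zeta$, this
holds for at most $C\delta^{2-N}$ values of $j$. So these frequencies
contribute at most $C\delta^{2-N}\sum_j\nn{v_j}_4^4\leq C\delta$ to
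$\nn{T-F_M*T}_2^2$, and~$(b)$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wave}]
Fix $z=(z_0,z')\in\R\times\R^N$ and set
\[
c_j=z_0+iz'\cdot\omega_j\,,\qquad X_j=z\cdot Y_j=2\re(c_jv_j)\,,\qquad
q_j=2|c_jv_j|^2\,.
\]
Let $X=\sum X_j$ and $q=\sum q_j=z_0^2\tr T+Tz'\cdot z'$. For $0\leq r\leq1$
let
\[
\Phi=\exp\bigl(irX-(1-r^2)q/2\bigr)\,,
\]
and let $\Phi_j$ be the same expression without $X_j$ and $q_j$. By
Lemma~\ref{lem:ent}, applied to $\Phi_j$ and to its conjugate, we have
$\E\int X_j\Phi_j\to0$. Taylor's formula gives
$X_j\Phi=X_j\Phi_j+irX_j^2\Phi+O(|v_j|^3)$. Hence
\[
\frac d{dr}\E\int\Phi=\E\int(iX+rq)\Phi
=r\,\E\int\Bigl(q-\sum X_j^2\Bigr)\Phi+O\Bigl(\sum\nn{v_j}_3^3\Bigr)+o(1)\,.
\]
Since $\sum X_j^2-q=2\re\sum c_j^2v_j^2$, the right hand side is
$O(\sqrt\delta)+o(1)$, by~$(a)$ of Lemma~\ref{lem:aver} and~\eqref{eq:sect}.
We integrate in $r$, using dominated convergence. By~\eqref{eq:sect} and~$(b)$
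of Lemma~\ref{lem:aver} we obtain
\[
\limsup_{R\to\infty}\left|\E\int e^{iz\cdot(v,\nabla v/R)}-
\E\int e^{-(z_0^2\tr T_Mv+(T_Mv)z'\cdot z')/2}\right|\leq C(z)\sqrt\delta\,.
\]
As $\delta$ is arbitrary, the limit is $0$. The two terms
in~\eqref{eq:wave} are thus the integrals of $G$ against two probability
measures which have bounded moments of every order, and whose characteristic
functions differ by $o(1)$. The assertion follows.
\end{proof}

%--------------------------------------------------------------------
\section{Behavior of the Rayleigh quotient near $p=2$}
From now on we write $\beta=\beta_N$, we fix $t\in\R\setminus\{0\}$ and we set
\[
p=2+\frac tR\,,\qquad R\to\infty\,.
\]
Constants denoted by $C$ may depend on $N$ and $t$, while those denoted by
$C_N$ depend only on $N$. Let
\[
G(a,z)=\tfrac14\bigl(|z|^2\log|z|^2-a^2\log a^2\bigr)\,,\qquad h=\widehat G\,,
\]
\[
\cS(u)=\int_\T G(u,\nabla u/R)\,dx\,,\qquad
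\cM_M(u)=\int_\T h(T_Mu)\,dx\,.
\]
We denote by $P_A$ the projection on the frequencies $||\xi|-R|\leq A$ and we
set $\|u\|_*=\|u\|+\|\nabla u\|/R$.

\begin{lem}\label{lem:S}
For real trigonometric polynomials $u,w$ with frequencies $|\xi|\leq R^3$, the
following facts hold uniformly:
\begin{itemize}
\item[$(a)$] $|Q_p(u)-Q_2(u)|\leq CQ_2(u)R^{-1}\log R$ if $u\neq0$;
\item[$(b)$] if $\|u\|=1$ and $|Q_2(u)-R|\leq\sqrt R$, then
$Q_p(u)=Q_2(u)+t\cS(u)+o(1)$;
\item[$(c)$] if $\|u\|_*,\|w\|_*\leq3$, then
$|\cS(u)-\cS(w)|\leq C\|u-w\|_*\log R$;
\item[$(d)$] if $u,w$ are in the range of $P_{\sqrt R}$ and
$\|u\|,\|w\|\leq1$, then
\[
|\cS(u)-\cS(w)|\leq C\|u-w\|+o(1)\,.
\]
\end{itemize}
\end{lem}
\begin{proof}
If $\|f\|=1$ and $\|f\|_\infty\leq R^C$, then $0\leq\int f^2\log f^2\leq
C\log R$ and, by Taylor's formula,
\[
\log\|f\|_p=\frac t{4R}\int f^2\log f^2+O\bigl(R^{-2}\log^2R\bigr)\,.
\]
Applying this to $u/\|u\|$ and $|\nabla u|/\|\nabla u\|$ we get~$(a)$
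and~$(b)$. Assertion~$(c)$ follows from the bound
$|\nabla G(a,z)|\leq C(1+|a|+|z|)\log R$, valid for $|a|,|z|\leq R^C$.

To prove~$(d)$, let $z=\nabla u/R$, $Z=\nabla^2u/R^2$ and $\varrho=1+u^2+|z|^2$.
An integration by parts gives
\[
\int(|z|^2-u^2)\log\varrho=-\int u\Bigl(u+\frac{\Delta u}{R^2}\Bigr)\log\varrho
-2\int\frac{u\,z\cdot(uz+Zz)}\varrho\,.
\]
The first term on the right is $O(R^{-1/2}\log R)$. Hence
\[
4\cS(u)=\int\left[|z|^2\log\frac{|z|^2}\varrho-u^2\log\frac{u^2}\varrho
-2\,\frac{u\,z\cdot(uz+Zz)}\varrho\right]+o(1)\,.
\]
As a function of $(u,z,Z)$, the integrand has gradient bounded by
$C(1+|u|+|z|+|Z|)$. Since $\|z\|+\|Z\|\leq C\|u\|$ on the range of
$P_{\sqrt R}$, assertion~$(d)$ follows.
\end{proof}

\begin{lem}\label{lem:h}
The following facts hold:
\begin{itemize}
\item[$(a)$] $\cM_M$ is uniformly continuous on the unit ball of $L^2(\T)$,
uniformly in $M$;
\item[$(b)$] for every $\eta>0$ and $s\in\{-1,1\}$ there exists a bounded,
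continuous, $O(N)$-equivariant map $B$, from positive semidefinite matrices to
symmetric matrices, such that
\[
s\,\bigl(B(\Sigma):\Sigma-h(\Sigma)\bigr)\leq\eta\,(1+\tr\Sigma)\,,\qquad
s\,\Bigl(\beta+\frac{\tr B(\Sigma)}N\Bigr)\geq0\,.
\]
\end{itemize}
\end{lem}
\begin{proof}
We have
\[
4h(\Sigma)=\E\left[(\Sigma g\cdot g)\log\frac{\Sigma g\cdot g}{\tr\Sigma}\right]
-\tr\Sigma\ \E\bigl[g_0^2\log g_0^2\bigr]\,.
\]
So $h$ is continuous, positively homogeneous of degree one, invariant under
$O(N)$ and of class $C^1$ on positive definite matrices. It is convex, as
$x\log(x/y)$ is jointly convex. Continuity and homogeneity give
\[
|h(\Sigma)-h(\Sigma')|\leq\eps\,(\tr\Sigma+\tr\Sigma')+C_\eps|\Sigma-\Sigma'|
\qquad\forall\eps>0\,,
\]
whence~$(a)$.

From $\E[|g|^2\log|g|^2]=N(\log2+(\Gamma'/\Gamma)(N/2+1))$ we get
$h(I/N)=-\beta$. Averaging over $O(N)$, we infer that
$h(\Sigma)\geq-\beta\tr\Sigma$. So for $s=1$ we can take $B=-\beta I$. For
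$s=-1$ take
\[
B(\Sigma)=\nabla h(\Sigma_\eps)\,,\qquad
\Sigma_\eps=\Sigma+\eps(1+\tr\Sigma)I\,.
\]
By convexity and homogeneity, $B(\Sigma):\Sigma'\leq h(\Sigma')$ for all
$\Sigma'\geq0$, with equality at $\Sigma_\eps$. Hence
$\tr B(\Sigma)\leq-N\beta<0$ and $B(\Sigma):\Sigma\geq h(\Sigma_\eps)$.
Assertion~$(b)$ follows for $\eps$ small.
\end{proof}

We work in two spaces of real trigonometric polynomials, which correspond to
the Neumann and Dirichlet conditions on $(0,\pi)^N$:
\begin{align*}
E^+&=\{u\text{ even in each variable, with frequencies }|\xi|\leq R^3\}\,,\\
E^-&=\{u\text{ odd in each variable, with frequencies }|\xi|\leq R+R^{1/4}\}\,.
\end{align*}
We set $n_R=2^{-N}|B_1|R^N$. Let $\mathcal V_M$ be the space of the fields $B$
of real symmetric matrices which are trigonometric polynomials of degree at
most $M$ in each variable and satisfy $B(\rho x)=\rho B(x)\rho$ for every
coordinate reflection $\rho$. For $B\in\mathcal V_M$, the operator
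$V_B=\cR^*B\cR$ commutes with these reflections and has norm at most
$\|B\|_\infty$.

\begin{lem}\label{lem:count}
Let $M$, $b$ and $\tau_0$ be fixed. For $R$ large and every $B\in\mathcal V_M$
with $\|B\|_\infty\leq b$, the number of the eigenvalues smaller than
$R+\tau_0$ of the compression of $D+tV_B$ to $E^\pm$ differs from
\[
n_R\left[1+\frac NR\Bigl(\tau_0-\frac tN\int_\T\tr B\,dx\Bigr)\right]
\]
by at most $C_NR^{N-1}$.
\end{lem}
This linear fact will be proved in the Appendix.

%--------------------------------------------------------------------
\section{Behavior of high eigenvalues}
For $\sigma=\pm1$ we set
\[
X^\sigma=\bigl\{u\in E^\sigma:\ \|u\|=1\,,\ \
\sigma\,(Q_p(u)-R+\beta t)\leq0\bigr\}\,.
\]
In the next statement it is essential that $C_N$ does not depend on $t$.

\begin{prop}\label{prop:key}
Let $k^+=n_R$ and $k^-=\dim E^--n_R$. For $R\geq R_0(N,t)$ we have
\[
\gamma(X^\sigma)\leq k^\sigma+C_NR^{N-1}\,.
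\]
\end{prop}
\begin{proof}
Let $\eta=1/(10|t|)$ and $\tau=R-\beta t+\sigma$. Let $B(\cdot)$ be given
by~$(b)$ of Lemma~\ref{lem:h}, with $s$ the sign of $\sigma t$. The integer
$M$ will be chosen at the end, and the constants $C$ will not depend on it.

\emph{Step 1: an adapted spectral condition.}
For $u\in X^\sigma$ let $B_u=F_M*B(T_Mu)$. This is an element of
$\mathcal V_M$, even and continuous in $u$, with $\|B_u\|_\infty\leq C$. Let
\[
q(u)=\langle V_{B_u}u,u\rangle=\int_\T B(T_Mu):T_Mu\,dx\,.
\]
By Lemma~\ref{lem:h},
\begin{equation}\label{eq:mult}
\sigma t\,\bigl(q(u)-\cM_M(u)\bigr)\leq2|t|\eta\,.
\end{equation}
For $B\in\mathcal V_M$, let $L_B$ be the compression of
$\sigma(D+tV_B-\tau)$ to $E^\sigma$ and let $L_B^-$ be its negative part. By
Lemma~\ref{lem:count} and the second inequality in~$(b)$ of
Lemma~\ref{lem:h}, there is an integer $k\leq k^\sigma+C_NR^{N-1}$ such that
$\operatorname{rank}L_{B_u}^-\leq k$ for all $u\in X^\sigma$.

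Let $d=\dim\mathcal V_M$. The union of the ranges of the operators $L_B^-$ of
rank at most $k$ is a semialgebraic cone of dimension at most $k+d$. So the
kernel of a generic linear map $\pi:E^\sigma\to\R^{k+d}$ meets this cone only
at $0$. Applying~\eqref{eq:genus} to $u\mapsto\pi L_{B_u}^-u$, we get
\begin{equation}\label{eq:red}
\gamma(X^\sigma)\leq\gamma(X')+k+d\,,\qquad
X'=\{u\in X^\sigma:\ L_{B_u}^-u=0\}\,.
\end{equation}

\emph{Step 2: the elements of $X'$ are almost monochromatic.}
Let $u\in X'$, $L=L_{B_u}$ and $e=\langle Lu,u\rangle\geq0$. We claim that
\begin{equation}\label{eq:lin}
\sigma\,\bigl(Q_2(u)+tq(u)-\tau\bigr)\geq e/4-o(1)\,.
\end{equation}
If $\sigma=1$, this follows from $Q_2(u)\geq\langle Du,u\rangle$. If
$\sigma=-1$, we have $L\leq R+C$, hence $\|Lu\|^2\leq(R+C)e$ and
$\|(D-R)u\|^2\leq(\|Lu\|+C)^2\leq\frac32Re+C$. Then~\eqref{eq:lin} follows from
\[
Q_2(u)\leq\frac{Q_2(u)^2+R^2}{2R}=\langle Du,u\rangle+\frac{\|(D-R)u\|^2}{2R}\,.
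\]

On the other hand $\sigma(Q_p(u)-\tau)\leq-1$. Together with~\eqref{eq:lin}
and~$(a)$ of Lemma~\ref{lem:S}, this gives $|Q_2(u)-R|+e\leq C\log R$.
Then~$(b)$ of the same lemma yields
\begin{equation}\label{eq:star}
e/4+\sigma t\,\bigl(\cS(u)-q(u)\bigr)\leq-1+o(1)\,.
\end{equation}

Given $A\geq1$, split $u=u_1+u_2$ according to the spectral intervals
$[0,\sqrt A]$ and $(\sqrt A,\infty)$ of $L$. Then $\|u_2\|^2\leq e/\sqrt A$ and
$\|(D-R)u_1\|\leq\sqrt A+C$, whence
\begin{equation}\label{eq:win}
\|u-P_Au\|\leq C(1+\sqrt e)\,A^{-1/4}\,.
\end{equation}
In particular $u'=P_{\sqrt R}u$ satisfies $\|u-u'\|\leq R^{-1/9}$. Since
\[
\|\nabla(u-u')\|^2\leq Q_2(u)^2-(R-\sqrt R)^2\|u'\|^2\,,
\]
we also have $\|u-u'\|_*\leq CR^{-1/9}$. By~$(c)$ and~$(d)$ of
Lemma~\ref{lem:S}, $\cS(u)=\cS(u')+o(1)$ is bounded. So~\eqref{eq:star} gives
the better estimate $e\leq C$.

Now we use~\eqref{eq:win} again, with~$(d)$ of Lemma~\ref{lem:S} and~$(a)$ of
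Lemma~\ref{lem:h}. We find $A=A(N,t)$, independent of $M$, such that $v=P_Au$
is not zero and
\[
|\cS(u)-\cS(v)|+|\cM_M(u)-\cM_M(v)|\leq\eta
\]
for $R$ large. From~\eqref{eq:mult} and~\eqref{eq:star} we conclude that
\begin{equation}\label{eq:nong}
\sigma t\,\bigl(\cS(v)-\cM_M(v)\bigr)\leq-\tfrac12\qquad\forall v\in P_AX'\,.
\end{equation}

\emph{Step 3: $X'$ has small genus.}
Choose $M$ according to Theorem~\ref{thm:wave}, for these $A$, $G$, $\eta$ and
for $K=32$. Suppose that $\gamma(X')>\lceil R^{N-1}\rceil$. Then the same is
true for $P_AX'$. By Theorem~\ref{thm:measure}, there is a random element $v$
of $P_AX'$ which satisfies~\eqref{eq:sub}. Hence
$|t|\,|\E(\cS(v)-\cM_M(v))|\leq1/10$, which contradicts~\eqref{eq:nong}. Since
$d$ does not depend on $R$, the assertion follows from~\eqref{eq:red}.
\end{proof}

The bound on $\gamma(X^-)$ produces a large sphere on which $Q_p$ is small.

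\begin{prop}\label{prop:sphere}
For $R\geq R_0(N,t)$ there exist $k\geq n_R-C_NR^{N-1}$ and an odd continuous
map $S^{k-1}\to E^-\setminus\{0\}$ on whose image $Q_p<R-\beta t+1$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:key} we have $\gamma(X^-)=O(R^{N-3/4})$. Write
$E^-=E_0\oplus E_1$, where $E_0$ is spanned by the first $\gamma(X^-)$ modes,
ordered by $|\xi|$, and $E_1$ by the others. Then the frequencies of $E_0$
satisfy $|\xi|\leq R/2$, and $k=\dim E_1\geq n_R-C_NR^{N-1}$. By Tietze's
theorem there is an odd continuous map $\Psi:E^-\to E_0$ with $\|\Psi\|=1$ on
$X^-$. For $w$ in the unit sphere of $E_1$ we set
\[
u=\frac{w+\Psi(w)}{\|w+\Psi(w)\|}\,.
\]
If $Q_2(u)\leq R-R^{1/4}$, the required bound follows from~$(a)$ of
Lemma~\ref{lem:S}. Otherwise
\[
(R-R^{1/4})^2\leq Q_2(u)^2\leq
\frac{(R+R^{1/4})^2+\|\Psi(w)\|^2R^2/4}{1+\|\Psi(w)\|^2}\,,
\]
whence $\|\Psi(w)\|\leq CR^{-3/8}$. So $w\notin X^-$, namely
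$Q_p(w)<R-\beta t$. Moreover $Q_2(u)\leq Q_2(w)\leq R+R^{1/4}$ and
$\|u-w\|_*\leq CR^{-3/8}$. By~$(b)$ and~$(c)$ of Lemma~\ref{lem:S} we conclude
that $Q_p(u)\leq Q_p(w)+o(1)$.
\end{proof}

We come to the main result.

\begin{thm}\label{thm:main}
For every $N\geq2$ and $\eta>0$ there exists $\delta>0$ such that, if
$0<|p-2|<\delta$, then
\[
\limsup_{m\to\infty}\left|
\frac{\bigl(\lambda_p^{(m)}\bigr)^{1/p}}{c_N(2)\,(m/|\Omega|)^{1/N}}
-1+\beta_N\,(p-2)\right|\leq\eta\,|p-2|
\]
for every nonempty bounded open subset $\Omega$ of $\R^N$ and every index.
\end{thm}
\begin{proof}
Fix $t$ with the sign of $p-2$ and let $R=t/(p-2)$, which is large if $p$ is
close to $2$. With $p$ fixed, we estimate
$\mathcal N(\Lambda)=\#\{m:\lambda_p^{(m)}<\Lambda^p\}$ as $\Lambda\to\infty$.

Tile $\R^N$ with cubes of side $\ell=\pi(R-\beta t+1)/\Lambda$. The number of
those contained in $\Omega$ is $j=(|\Omega|+o(1))\ell^{-N}$. Rescale the map of
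Proposition~\ref{prop:sphere} to each of them. The join of these maps is an
odd continuous map $S^{jk-1}\to W^{1,p}_0(\Omega)\setminus\{0\}$. Since the
supports are disjoint, we have $Q_p<\Lambda$ on its image. Hence
\begin{equation}\label{eq:low}
\liminf_{\Lambda\to\infty}\frac{\mathcal N(\Lambda)}{\Lambda^N}\geq
|\Omega|\,\frac{n_R-C_NR^{N-1}}{\pi^N(R-\beta t+1)^N}\,.
\end{equation}

Now take cubes of side $\ell=\pi(R-\beta t-1)/\Lambda$. Let
$u\in W^{1,p}_0(\Omega)\setminus\{0\}$, extended by zero, satisfy
$Q_p(u)<\Lambda$. Then
\begin{equation}\label{eq:cube}
\|\nabla u\|_{L^p(Q)}<\Lambda\|u\|_{L^p(Q)}
\end{equation}
for some cube $Q$. By the Poincar\'e--Sobolev and H\"older inequalities, such a
cube satisfies $|Q\cap\Omega|\geq c|Q|$ with $c=c(N,p,R)>0$. The cubes
contained in $\Omega$ cover it up to measure $o(1)$. So the number of the cubes
with $|Q\cap\Omega|\geq c|Q|$ is again $j=(|\Omega|+o(1))\ell^{-N}$.

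For each of them, rescale $u|_Q$ to $(0,\pi)^N$, extend it evenly to a function
$\tilde u$ on $\T$ and set
$L_Qu=F_{\lfloor R^3/\sqrt N\rfloor}*\tilde u\in E^+$. Then
\[
\|\nabla L_Qu\|_p\leq\|\nabla\tilde u\|_p\,,\qquad
\|\tilde u-L_Qu\|_p\leq CR^{-3}\log R\ \|\nabla\tilde u\|_p\,.
\]
Thus~\eqref{eq:cube} implies that $L_Qu$ is a positive multiple of an element
of $X^+$. Let $\Psi:E^+\to\R^{\gamma(X^+)}$ be odd, continuous, positively
homogeneous and without zeros on $X^+$. Then the odd map
$u\mapsto(\Psi(L_Qu))_Q$ has no zeros on $\{Q_p<\Lambda\}$. It follows that
$\mathcal N(\Lambda)\leq j\gamma(X^+)$ and, by Proposition~\ref{prop:key},
\begin{equation}\label{eq:up}
\limsup_{\Lambda\to\infty}\frac{\mathcal N(\Lambda)}{\Lambda^N}\leq
|\Omega|\,\frac{n_R+C_NR^{N-1}}{\pi^N(R-\beta t-1)^N}\,.
\end{equation}

By~\eqref{eq:low} and~\eqref{eq:up}, the upper limit in the statement is at
most $C_N/R=C_N|p-2|/|t|$, provided that $R\geq R_0(N,t)$. It remains to choose
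$|t|=C_N/\eta$.
\end{proof}

\begin{cor}
For every index for which the Weyl law~\eqref{eq:weyl} holds, in particular for
the cohomological index and for the cogenus, the function $c_N$ is
differentiable at $p=2$ and $c_N'(2)=-\beta_N\,c_N(2)$.
\end{cor}

\begin{rem}
A count of the plane waves which solve the equation suggests the value
$c_N(p)=2\pi_p|B_1|^{-1/N}$, where $\pi_p=2\pi(p-1)^{1/p}/(p\sin(\pi/p))$. This
is correct for $N=1$. Since $\pi_p$ has zero derivative at $p=2$, it is wrong
for every $N\geq2$ and every $p\neq2$ close to $2$.
\end{rem}

%--------------------------------------------------------------------
\section{Nonvariational eigenvalues of rectangles}
Let $\sigma_p(\Omega)$ be the set of all the eigenvalues of~\eqref{eq:main}.

\begin{thm}\label{thm:rect}
There exists $p_0<2$ such that, for every $p\in(p_0,2)$ and almost every $a>0$,
the rectangle $\Omega=(0,\pi)\times(0,\pi/a)$ satisfies, for every index,
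\[
\limsup_{\lambda\to\infty}
\frac{\#\bigl(\sigma_p(\Omega)\cap(0,\lambda)\bigr)}
{\#\{m:\ \lambda_p^{(m)}<\lambda\}}\geq1+\frac{2-p}{40}\,.
\]
\end{thm}
Observe that the numerator counts distinct numbers, while the denominator
takes multiplicity into account.

In this section $\eps=2-p$ is small and positive, and the square
$Q=(0,\pi)^2$ carries the normalized measure. For $\mu>0$ let
$|z|_\mu^2=z_1^2+\mu z_2^2$ and
\[
\ell(\mu)=\min\left\{\int_Q|\nabla u|_\mu^p:\ u\in W^{1,p}_0(Q)\,,\
\int_Q|u|^p=1\right\}\,.
\]
The positive minimizer $u_\mu$ is unique~\cite{l90}. Hence $\ell$ is of class
$C^1$, with
\begin{equation}\label{eq:der}
\ell'(\mu)=\frac p2\int_Q|\nabla u_\mu|_\mu^{p-2}(\partial_yu_\mu)^2\,.
\end{equation}
Moreover $\ell$ is concave, being an infimum of concave functions.

\begin{lem}\label{lem:ell}
The following facts hold:
\begin{itemize}
\item[$(a)$] $|\ell(\mu)-1-\mu|+|\ell'(\mu)-1|\leq C\eps$ for $0<\mu\leq1$;
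\item[$(b)$] for every $\mu_0\in(0,1)$, the Lipschitz constant of $\ell'$ on
$[\mu_0,1]$ tends to $0$ as $\eps\to0$.
\end{itemize}
\end{lem}
\begin{proof}
We use two standard estimates, uniform for $p\in[3/2,2]$ and
$\mu\in[\mu_0,2]$. By odd reflection and the interior estimate
of~\cite{lieberman}, $u_\mu$ is bounded in $C^{1,\alpha}(\overline Q)$ for some
$\alpha>0$. By the Harnack inequality~\cite{trudinger} along a chain of balls,
$u_\mu\geq c\operatorname{dist}(\cdot,\partial Q)^C$. Therefore, as $\eps\to0$
and uniformly in $\mu$,
\[
u_\mu\to\varphi:=2\sin x\sin y\quad\text{in $C^1(\overline Q)$}\,,\qquad
u_\mu^{p-2}\to1\quad\text{in $L^2(Q)$}\,.
\]

Let $\ell_0=(\pi_p/\pi)^p=1+O(\eps)$ be the first eigenvalue on $(0,\pi)$ and
let $f>0$ be its eigenfunction. Clearly $\ell\geq\ell_0$. Testing with
$f(x)\sin y$ and using the concavity of $r\mapsto r^{p/2}$, we get
\[
\ell(\mu)\leq\ell_0+\mu\ \frac p2\
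\frac{\int_0^\pi|f'|^{p-2}f^2}{\int_0^\pi f^p}\
\frac{\int_0^\pi\sin^{p-2}y\,\cos^2y}{\int_0^\pi\sin^py}\,.
\]
As $(p-1)|f'|^p+\ell_0f^p$ is constant, these are Beta integrals. So the
coefficient of $\mu$ is smooth in $p$ near $2$, and it equals $1$ at $p=2$. By
concavity, $\ell'\leq1+C\eps$. On the other hand, the gradient bound gives
\[
\ell(2)\geq C^{-\eps}\int_Q|\nabla u_2|_2^2\geq3C^{-\eps}\int_Qu_2^2
\geq3-C\eps\,.
\]
Hence $\ell'(\mu)\geq\ell(2)-\ell(1)\geq1-C\eps$ for $\mu\leq1$, and~$(a)$
follows.

Let now $\mu,\bar\mu\in[\mu_0,1]$, $u=u_\mu$, $\bar u=u_{\bar\mu}$,
$w=\bar u-u$ and $a_\mu(z)=|z|_\mu^{p-2}(z_1,\mu z_2)$. The two equations give
\begin{multline*}
\int(a_\mu(\nabla\bar u)-a_\mu(\nabla u))\cdot\nabla w
-\ell(\mu)\int(\bar u^{p-1}-u^{p-1})w\\
=(\ell(\bar\mu)-\ell(\mu))\int\bar u^{p-1}w
-\int(a_{\bar\mu}(\nabla\bar u)-a_\mu(\nabla\bar u))\cdot\nabla w\,.
\end{multline*}
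From $\int\bar u^p=\int u^p$ we get $\int\varphi w=o(1)\|w\|_2$, and we have
$\int\partial_y\varphi\,\partial_yw=\int\varphi w$. Since
$\partial_\mu a_\mu(z)\to(0,z_2)$ uniformly on bounded sets, the right hand
side is $o(1)|\bar\mu-\mu|\,\|\nabla w\|_2$. The gradients are bounded, $p<2$
and $(\bar u^{p-1}-u^{p-1})w\leq u^{p-2}w^2$. So the left hand side is at least
\[
\int|\nabla w|_\mu^2-(1+\mu)\int w^2-o(1)\|\nabla w\|_2^2
\geq c\,\|\nabla w\|_2^2\,,
\]
where we have used that $1+\mu$ is the first eigenvalue, and a simple one, of
the linear problem. Thus $\|\nabla w\|_2=o(1)|\bar\mu-\mu|$. On bounded sets,
the integrand of~\eqref{eq:der} is uniformly Lipschitz continuous in the
gradient, and its derivative in $\mu$ is $O(\eps)$. Assertion~$(b)$ follows.
\end{proof}

For $\xi_1,\xi_2>0$ let $F(\xi)=\xi_1\,\ell(\xi_2^2/\xi_1^2)^{1/p}$. Then
$F(\xi)^p$ is the first eigenvalue of the rectangle of sides $\pi/\xi_1$ and
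$\pi/\xi_2$. So $F$ is symmetric and homogeneous of degree one, and
$F(\xi)\geq|\xi|/2$ by Lemma~\ref{lem:ell}. By odd reflection, $F(j,al)^p$
belongs to $\sigma_p(\Omega)$ for all positive integers $j,l$.

\begin{lem}\label{lem:area}
The set $\{F<1\}$ has area at least
$\frac\pi4\,(1-2\beta'\eps-C\eps^2)$, where
\[
\beta'=\frac18-\frac{7\zeta(3)-6}{4\pi^2}=0.06384\ldots
\]
\end{lem}
\begin{proof}
Testing with $\varphi$, we get
$F(\cos\theta,\sin\theta)\leq1-\eps S(\theta)+C\eps^2$, where
\[
4S(\theta)=\int_Qf_\theta\log f_\theta-\int_Q\varphi^2\log\varphi^2\,,\qquad
f_\theta=\varphi_x^2\cos^2\theta+\varphi_y^2\sin^2\theta\,.
\]
It is enough to show that the mean of $S$ over $(0,\pi/2)$ is $-\beta'$. The
last integral equals $2-2\log2$. For $x,y\in(0,\pi/2)$ we have
$f_\theta=|\sin(x+y)-e^{2i\theta}\sin(x-y)|^2$. Expanding the logarithm in
Fourier series, we find that the mean of $f_\theta\log f_\theta$ in $\theta$ is
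\[
\bigl(\sin^2(x+y)+\sin^2(x-y)\bigr)\log\sin^2(x+y)+2\sin^2(x-y)\,.
\]
The mean of this expression over $(0,\pi/2)^2$ is
\[
\frac8{\pi^2}\int_0^{\pi/2}\Bigl(2s-s\cos2s-\frac{\sin2s}2\Bigr)\log\sin s\,ds
+1-\frac4{\pi^2}=\frac32-2\log2+\frac{7\zeta(3)-6}{\pi^2}\,.
\]
Indeed, the integrals over $(0,\pi/2)$ of $\log\sin s$ against $s$, $s\cos2s$
and $\sin2s$ are $\frac7{16}\zeta(3)-\frac{\pi^2}8\log2$,
$\frac12-\frac{\pi^2}{16}$ and $-\frac12$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
We first show that almost all the numbers $F(j,al)$ are distinct. The function
\[
\alpha=\frac{\xi_2\,\partial_2F}F=\frac{2\mu\,\ell'(\mu)}{p\,\ell(\mu)}\,,
\qquad\mu=\frac{\xi_2^2}{\xi_1^2}\,,
\]
depends only on the direction of $\xi$. We regard it as a function of
$s=\log\mu$, so that $\alpha(-s)=1-\alpha(s)$. Call $s\leq0$ \emph{bad} if
$\alpha(s')\geq\alpha(s)$ for some $s'<s$, and call $s>0$ bad if $-s$ is bad.

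By~$(a)$ of Lemma~\ref{lem:ell}, for $s\leq0$ the function $\log(\mu/\ell)$ has
derivative at least $1/3$, while $\log\ell'$ is nonincreasing with total
variation at most $C\eps$. If $s\leq0$ is bad, then $\log\ell'$ decreases by at
least $(s-s')/3$ on $[s',s]$. So $s-s'\leq C\eps$ and, by the weak type maximal
inequality, the bad set has measure at most $C\eps$. By~$(b)$ of
Lemma~\ref{lem:ell}, it leaves every bounded interval as $\eps\to0$. Hence, in
terms of the angle $\theta=\arctan e^{s/2}$, the bad directions have measure
$b=o(\eps)$. Moreover $s=0$ is not bad, so that $\alpha<1/2$ for $s<0$ and
$\alpha>1/2$ for $s>0$. It follows that $\alpha$ is injective on the remaining
directions, which we call good.

Suppose that $F(j,al)=F(j',al')$ with $(j,l)\neq(j',l')$, and that both
directions are good. By homogeneity the directions are different. As
$a\,\partial_a\log F(j,al)=\alpha$, the number $a$ is an isolated zero of the
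difference of the two sides. Therefore, for $a$ outside a countable set, the
numbers $F(j,al)$ with good direction are distinct.

Let $Z$ be the set of the $\xi$ with bad direction and $|\xi|\leq2$. It has
area $2b$. Let $n(\Lambda,a)$ be the number of the points $(j,al)$ in
$\Lambda Z$. For any compact interval $I\subseteq(0,\infty)$, the function
$\xi\mapsto\int_I\mathbf 1_Z(\xi_1,a\xi_2)\,da$ is bounded, has bounded support
and is continuous in the open quadrant. Its Riemann sums converge, so that
\[
\lim_{\Lambda\to\infty}\int_I\frac{n(\Lambda,a)}{\Lambda^2}\,da
=\int_I\frac{2b}a\,da\,.
\]
By Fatou's lemma and the arbitrariness of $I$, we have
$\liminf_\Lambda\Lambda^{-2}n(\Lambda,a)\leq2b/a$ for almost every $a$. From
Lemma~\ref{lem:area} we infer that, for almost every $a$,
\[
\limsup_{\Lambda\to\infty}
\frac{\#\bigl(\sigma_p(\Omega)\cap(0,\Lambda^p)\bigr)}{\Lambda^2}
\geq\frac\pi{4a}\,\bigl(1-2\beta'\eps-o(\eps)\bigr)\,.
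\]
On the other hand, Theorem~\ref{thm:main} gives
\[
\limsup_{\Lambda\to\infty}\frac{\#\{m:\ \lambda_p^{(m)}<\Lambda^p\}}{\Lambda^2}
\leq\frac\pi{4a}\,\bigl(1-2\beta_2\eps+o(\eps)\bigr)\,.
\]
Both remainders are independent of $a$ and of the index. Since
$2(\beta_2-\beta')=0.0257\ldots>1/40$, the assertion follows.
\end{proof}

\begin{rem}
For $p=2$ the numbers $F(j,al)^p$ exhaust the spectrum of the rectangle, so
their density is a second natural candidate for the Weyl constant. Since
$\beta'<\beta_2$, this candidate too is wrong for $p<2$ close to $2$.
\end{rem}

%--------------------------------------------------------------------
\section{Appendix}
We prove Lemma~\ref{lem:count} by an averaging argument in the line
of~\cite{weinstein}. Consider the $C^*$-algebra generated on $L^2(\T)$ by the
multiplications by continuous functions, the Fourier multipliers
$f(\xi/|\xi|)$ with $f\in C(S^{N-1})$, and the compact operators. Its quotient
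by the compact operators is $C(\T\times S^{N-1})$, and the class of an operator
is called its symbol. The commutator $[D,e^{ik\cdot x}]$ belongs to this algebra
and has symbol $(k\cdot\omega)e^{ik\cdot x}$.

\begin{proof}[Proof of Lemma~\ref{lem:count}]
The admissible fields $B$ form a compact set. A perturbation of $tV_B$ of norm
at most $1$ moves each eigenvalue by at most $1$. Thus, by a finite covering,
it is enough to treat a fixed $B$. Let $H=D+tV_B$ and $\tau=R+\tau_0$. The
symbol of $tV_B$ is a finite sum
\[
t\,B(x)\omega\cdot\omega=\sum_kV_k(\omega)e^{ik\cdot x}\,,
\]
and the mean of $V_0$ over $S^{N-1}$ is $\frac tN\int\tr B$. For $\delta>0$, let
$\Phi$ be the skew-adjoint part of
\[
\sum_{k\neq0}e^{ik\cdot x}\phi_k(\xi/|\xi|)\,,\qquad
\phi_k(\omega)=\frac{(k\cdot\omega)\,V_k(\omega)}{(k\cdot\omega)^2+\delta^2}\,.
\]
Then $\Phi$ commutes with the coordinate reflections, and $[D,\Phi]$ has the
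real symbol $\sum(k\cdot\omega)\phi_k(\omega)e^{ik\cdot x}$. Since
\[
e^\Phi De^{-\Phi}=D-\int_0^1e^{s\Phi}[D,\Phi]e^{-s\Phi}\,ds\,,
\]
we have $e^\Phi He^{-\Phi}=D+W$, where the symbol of $W$ lies between
\[
f_\pm(\omega)=V_0(\omega)\pm\sum_{k\neq0}
\frac{\delta^2\,|V_k(\omega)|}{(k\cdot\omega)^2+\delta^2}\,.
\]
Fix $\delta$ so small that the last sum has mean at most $1$. Up to operators of
finite rank, independent of $R$, we have
$f_-(\xi/|\xi|)-1\leq W\leq f_+(\xi/|\xi|)+1$.

The functions $f_\pm$ are invariant under the reflections. Let $f$ be any
continuous function with this invariance, and let $\bar f$ be its mean. On the
functions of the given parity, the eigenvalues of $D+f(\xi/|\xi|)$ below $\tau$
correspond to the lattice points of the positive orthant, closed or open, with
$|\xi|+f(\xi/|\xi|)<\tau$. For $R$ large, $f(\xi/|\xi|)$ varies by less than $1$
on each unit cube near $|\xi|=R$. Comparing with the volume, we see that the
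number of these points is $n_R[1+N(\tau_0-\bar f)/R]$, up to $C_NR^{N-1}$. By the
minimax principle, the assertion holds for $H$ on the space of all the functions
of the given parity.

The compression to $E^\pm$ can only decrease the number of the eigenvalues below
$\tau$. Conversely, let $P$ be the projection on $E^\pm$ and let $\Pi$ be the
spectral projection of $H$ on $(-\infty,\tau-1)$. We have $D\geq R+R^{1/4}$ on
the range of $1-P$. The $\sin\Theta$ theorem~\cite{dk} then gives
$\|(1-P)\Pi\|\leq|t|b/(R^{1/4}-\tau_0)=o(1)$. Hence, for $u\neq0$ in the range of
$\Pi$,
\[
\langle(H-\tau)Pu,Pu\rangle\leq\langle(H-\tau)u,u\rangle+o(1)\|u\|^2<0\,.
\]
So the compression has at least $\operatorname{rank}\Pi$ eigenvalues below
$\tau$, and the proof is complete.
\end{proof}

%--------------------------------------------------------------------
\end{document}
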